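# The community recovery threshold in uniform and preferential attachment graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when two symmetric communities can be recovered in a network grown by uniform or affine preferential attachment. Above an explicit threshold, a polynomial-time algorithm succeeds from one unlabelled snapshot. At and below it, every method fails, even given the whole history. When the threshold is nontrivial, the transition has infinite order. We also find the clustering threshold asked for by Ben-Hamou and Velona, and show that no consistent test distinguishes the symmetric community modulated recursive tree from the uniform recursive tree.

## 1. Introduction

### The model

Fix an integer $m\ge1$ and reals $\beta\ge0$ and $\theta\in(-1,1)$. Start with vertices $1,2$, joined by an edge, with spins $\sigma_1=1$ and $\sigma_2=-1$. Each vertex $v\ge3$ receives an independent uniform spin $\sigma_v\in\{\pm1\}$. It then sends $m$ edges, one at a time, to earlier vertices, called its *parents*. A vertex $u$ starts with weight $w_u=1$ and gains $\beta$ whenever an edge is sent to it.

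Just before $v$ sends an edge $e$, put
$$W_e=\sum_{u<v}w_u,\qquad r_e=W_e^{-1}\sum_{u<v}\sigma_uw_u .$$
The edge chooses a sign $s_e$, and then a head $u<v$ of spin $s_e$ with probability proportional to $w_u$. We allow two rules for the sign.

* **Modulated:** $\mathbb P(s_e=s)=(1+\theta\sigma_vs)/2$.
* **Weighted:** $\mathbb P(s_e=s)\propto(1+\theta\sigma_vs)(1+sr_e)$. Equivalently, $u$ is chosen proportionally to $(1+\theta\sigma_u\sigma_v)w_u$.

Let $G_n$ be the resulting multigraph on $[n]$.

For $m=1$, the modulated rule gives the symmetric community modulated trees of Bhamidi, Fan, Fraiman and Nobel [1], with $p=1/2$ and $q=(1+\theta)/2$. Their recursive tree (CMRT) has $\beta=0$, and their preferential attachment tree has $\beta=1/\alpha$. The weighted rule with $\beta=1/m$ is the sequential version of the symmetric Barabási–Albert model with communities [2, 3].

The *overlap* of an estimator $\hat\sigma\in[-1,1]^n$ is $\operatorname{ov}(\hat\sigma)=n^{-1}|\sum_v\hat\sigma_v\sigma_v|$. *Weak recovery* means $\operatorname{ov}(\hat\sigma)\ge c$ for a constant $c>0$, with probability tending to one (w.h.p.).

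### Previous work

For the two-community stochastic block model, the weak recovery threshold was established by Mossel, Neeman and Sly and by Massoulié [4, 5]. To my knowledge, no such threshold was known for any of the models above.

The paper [1] derives degree and height asymptotics. It raises the problem of recovering the types, and remarks that distinguishing the CMRT with $p=1/2$ from the uniform recursive tree appears difficult. Hajek and Sankagiri [3] derive a message passing algorithm under an independence assumption, with known arrival times. The simpler estimators they analyse exploit different degree growth in different communities, which is absent in the symmetric case. Wang and Xu [6] recover the labels of central vertices in a different growth model.

Ben-Hamou and Velona [7] study a *paired* tree. At each time two nodes of opposite types arrive. Each independently selects the other type with probability $q$, and its own type otherwise, and attaches to a uniform earlier node of the selected type. With arrival times observed, they achieve weak recovery in exponential time for $q\le1/50$. They ask for the threshold, suggesting $q=1/4$, and for a polynomial-time algorithm.

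### Results

Set $\pi_c=1$ if $m=1$. For $m\ge2$, set
$$\pi_c=\frac{(1-\beta m)_+}{2m+2\sqrt{m(m-1)(1+\beta)}} .$$
This is the percolation threshold of the model without communities [8, 9].

**Theorem 1.** Under either rule:

(a) If $\theta^2>\pi_c$, a randomized polynomial-time algorithm, depending on $(m,\beta,\theta)$, achieves weak recovery from the unlabelled, undirected graph $G_n$.

(b) If $\theta^2\le\pi_c$, every estimator has $\operatorname{ov}(\hat\sigma)\to0$ in probability, even if it knows the arrival order.

(c) If $m\ge2$ and $\beta m<1$, there are $c,C>0$, depending only on $(m,\beta)$, such that for $\theta^2>\pi_c$ every estimator satisfies
$$\limsup_n\mathbb E\operatorname{ov}(\hat\sigma)^2\le C\exp\big(-c/\sqrt{\theta^2-\pi_c}\big).$$

Thus recovery is never possible in the symmetric trees of [1]. In the Barabási–Albert graph with $m\ge2$, it is possible for every $\theta\ne0$.

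**Theorem 2.** In the paired tree with observed times and $0<q<1$, weak recovery is possible if and only if $|1-2q|>\sin(\pi/8)$, and then in polynomial time. For $q\le1/2$, the threshold is therefore $q=0.3086\ldots$.

**Theorem 3.** Take the modulated rule with $\beta=0$.

(a) If $m=1$, the law of the infinite history $(G_n)_{n\ge2}$ and that of the uniform recursive tree are mutually absolutely continuous. Hence no test between them, and no estimator of $\theta$, is consistent.

(b) If $m\ge2$, then $\theta^2$ can be estimated consistently from the unlabelled graph, even below the recovery threshold.

### Method

The main work is Theorem 1(a). The classical block model proofs count paths of logarithmic length. Our proof uses only neighbourhoods of bounded radius, which lets it handle dependent edges and infinite-variance degrees.

We show that on any locally tree-like graph, the approximate kernel of the Bethe Hessian has arbitrarily small entropy per vertex. Above the threshold, this kernel contains a vector correlated with $\sigma$. A few held-out edges can then test all vectors in the kernel simultaneously, and a convex program finds a good one.

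The Bethe Hessian was introduced for clustering in [10], and our choice of its parameter follows [11]. Local test vectors for it appear in [12, 13], and [13] also uses its positivity on trees. Held-out edges are used for validation in [14].

## 2. Local structure

Put $\chi=1/(1+\beta m)$, so that $W_e\sim v/\chi$. Call the collection $(\sigma_v,s_e)$ the *skeleton*. Since $r_e$ is determined by the earlier skeleton, the skeleton can be generated first and the heads afterwards.

Almost surely $r_e\to0$. For the modulated rule this is the law of large numbers. For the weighted rule,
$$\mathbb E[s_e\mid\text{past}]=\frac{\theta\sigma_v+r_e}{1+\theta\sigma_vr_e}.$$
Let $r$ be the value of $r_e$ at the first edge of $v$. Averaging over $\sigma_v$ gives $r(1-\theta^2)/(1-\theta^2r^2)+O(1/v)$. The martingale strong law therefore gives $\limsup|r_e|\le\beta m\chi\limsup|r_e|$, and $\beta m\chi<1$.

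Consequently the conditional law of the spin and edge signs of $v$ converges to that of $(\sigma,\sigma\xi_1,\dots,\sigma\xi_m)$. Here $\sigma$ is uniform and the $\xi_j$ are independent signs of mean $\theta$. The empirical law converges almost surely to the same limit.

The next lemma adapts the urn representation of Berger, Borgs, Chayes and Saberi [15]. A *fitness* is a Gamma variable of mean $1$ and variance $\beta$, or the constant $1$ if $\beta=0$.

**Lemma 4.** There are i.i.d. fitnesses $\Gamma_u$, independent of the skeleton, and random probability measures $\mu_v^s$ on $\{u<v:\sigma_u=s\}$ with the following properties.

Given the skeleton, fitnesses and measures, the heads are independent, and an edge $e$ sent by $v$ has head law $\mu_v^{s_e}$. For $3\le u\le v$, the measure $\mu_u^s$ is $\mu_v^s$ conditioned on $[u-1]$. For each $\delta>0$, almost surely, uniformly in $\delta n\le u<v\le n$,
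$$\mu_v^s([u])=(u/v)^\chi+o(1),\qquad \mu_v^{\sigma_u}(u)=(2\chi+o(1))\,\Gamma_u u^{\chi-1}v^{-\chi}.\tag{1}$$

*Proof.* Fix the skeleton. Choose each head by asking the vertices of the required spin, from latest to earliest, whether they take the edge. The successive answers of $u\ge3$ form a Pólya urn with reinforcement $\beta$ and initial weights $(1,N_u)$. Here $N_u\sim u/(2\chi)$ is the weight of the earlier vertices of spin $\sigma_u$, just after $u$ sends its edges. Different urns are independent.

For $\beta>0$, the answers of $u$ are conditionally i.i.d. with success probability $\psi_u\sim\mathrm{Beta}(1/\beta,N_u/\beta)$. Write $\psi_u=\Gamma_u/(\Gamma_u+\Gamma_u')$, where $\Gamma'_u$ is an independent Gamma variable of mean $N_u$ and variance $\beta N_u$. For $\beta=0$, take $\Gamma'_u=N_u$. With $\psi_1=\psi_2=1$,
$$\mu_v^s(u)=\mathbf 1_{\{\sigma_u=s\}}\psi_u\prod_{u<j<v,\ \sigma_j=s}(1-\psi_j).$$
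Chernoff bounds give $\Gamma'_u/N_u\to1$ and $\Gamma_u=O(\log u)$ almost surely. Hence $\psi_u=(2\chi+o(1))\Gamma_u/u$. By the strong law and summation by parts, the product is $(u/v)^\chi+o(1)$, uniformly in the stated range. ∎

Define a rooted tree $T$ whose vertices carry a time $t\in(0,1)$ and a fitness $\Gamma$.

* The root has a uniform time and an independent fitness.
* Each vertex has $m$ new parents, or $m-1$ if it was reached from one of its parents. They have size-biased fitnesses and times $tU^{1/\chi}$, with independent uniform $U$.
* Each vertex has new children at the points of a Poisson process of intensity $m\chi\Gamma t^{\chi-1}y^{-\chi}\,dy$ on $(t,1)$. They have ordinary fitnesses.

For $\beta>0$, this is the Pólya point tree of [9, 15], with their parameter $\delta$ equal to $1/\beta-m$. Every vertex has finitely many descendants: times increase along chains of children, so the expected number in generation $k$ is at most $C_t^k/k!$.

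A *broadcast* on a tree gives the root a uniform spin and multiplies the spin by an independent sign of mean $\theta$ across each edge.

**Lemma 5.** The graph $G_n$, with its orientations, times $v/n$ and spins, converges locally in probability to $T$ with a broadcast. That is, vertex averages of bounded functions of fixed-radius balls, almost everywhere continuous in the times, converge in probability to their expectations on $T$.

*Proof.* Condition as in Lemma 4, and explore from a uniform vertex. To explore $u$, reveal the heads of its remaining outgoing edges and all remaining edges with head $u$. Stop if more than $1/\delta$ vertices are found, or if one has time below $\delta$ or fitness above $1/\delta$.

Before stopping, the unrevealed heads remain independent, each conditioned only to avoid a set of mass $O(1/n)$. By (1) and the laws of large numbers for the skeleton and fitnesses, an outgoing edge from time $t$ asymptotically finds a parent of time $tU^{1/\chi}$, size-biased fitness and spin $s_e$.

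Half of the edges sent in any interval of times have sign $\sigma_u$. These hit $u$ independently, with the probabilities in (1). So the children converge to the stated Poisson process. Among edges of sign $s$, a fraction $(1+\theta)/2$ have a source of spin $s$. For every newly found vertex of spin $\sigma$, the unused edge signs asymptotically have the form $\sigma\xi_j$ with fresh $\xi_j$.

The probability of finding any vertex twice before stopping is $o(1)$. Letting $\delta\to0$ gives convergence in distribution. Explorations from two independent roots have independent limits by the same argument, so the variances of the vertex averages vanish. ∎

The same proof allows additional i.i.d. marks. Let $\zeta(\pi)$ be the probability that the root of $T$ has an infinite cluster in bond percolation with parameter $\pi$.

**Lemma 6.** For $\pi<1$, we have $\zeta(\pi)>0$ if and only if $\pi>\pi_c$. If $m\ge2$, $\beta m<1$ and $\pi>\pi_c$, then $\zeta(\pi)\le C\exp(-c/\sqrt{\pi-\pi_c})$.

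*Proof.* If $m=1$, the only ray from the root is its ancestral line, so $\zeta(\pi)=0$.

Let $m\ge2$. Hazra, van der Hofstad and Ray [9] prove that the percolated Pólya point tree survives with positive probability when $\pi>\pi_c$. This covers $\beta>0$. For $\beta=0$, Bollobás and Riordan [8] prove that the percolated uniform attachment graph w.h.p. has a component of linear size when $\pi>\pi_c$. They sample parents without replacement, which changes only $O(\log n)$ edges in expectation. Their graph therefore has local limit $T$, and a linear component forces $\zeta(\pi)>0$.

For the upper bounds we may assume $\beta m<1$, that is, $\chi>1/2$. Give a vertex type 1 if it is reached as a parent and type 2 if it is reached as a child. Put
$$M=\begin{pmatrix}m&m(1+\beta)\\ m-1&m\end{pmatrix}.$$
In the coordinate $x=\log t$, a type $i$ vertex has new parents with mean intensity $M_{i1}\chi e^{\chi(x'-x)}$ on $x'<x$. It has new children with mean intensity $M_{i2}\chi e^{(1-\chi)(x'-x)}$ on $x<x'<0$. The root's intensities are at most those of type 1.

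After multiplication by $e^{-(x'-x)/2}$, these intensities become $M_{ij}\chi e^{-(\chi-1/2)|x'-x|}$. The Perron eigenvalue of $\chi M/(\chi-1/2)$ is $1/\pi_c$. Normalizing by the Perron vector defines a walk $X$ from $\log t$. Its types form a Markov chain, and it steps down or up, according to type, by independent exponentials of rate $\chi-1/2$. For root time $t$ and any set $E$ of trajectories,
$$\mathbb E\,\#\{k\text{-step paths from the root with log-times in }E\}\le Ct^{-1/2}\pi_c^{-k}\,\mathbb E[e^{X_k/2};X\in E].$$

Let $\ell\ge1$. Condition on the types and apply Berry–Esseen to blocks of $\lceil C\ell^2\rceil$ steps. This shows that $X$ stays in $[-\ell,0]$ for $k$ steps with probability at most $2e^{-ck/\ell^2}$.

Suppose $\pi/\pi_c\le e^{c/(2\ell^2)}$. Then the expected number of open $k$-step paths confined to $[-\ell,0]$ tends to zero. The expected number of open paths that start in this interval and end at their first exit is at most $C\ell^2e^{-\ell/2}$. Hence
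$$\zeta(\pi)\le e^{-\ell}+C\ell^2e^{-\ell/2}.$$
For $\pi\le\pi_c$, let $\ell\to\infty$. For $\pi$ slightly larger, take $\ell$ of order $(\pi-\pi_c)^{-1/2}$. Enlarging $C$ covers the remaining $\pi$. ∎

## 3. Impossibility: proof of Theorem 1(b) and (c)

By Lemma 6, it suffices to prove
$$\limsup_n\mathbb E\operatorname{ov}(\hat\sigma)^2\le\sqrt{\zeta(\theta^2)}.\tag{2}$$
As in [4], we establish an approximate Markov property. Given the labelled graph, the posterior of $\sigma$ is proportional to
$$\Phi(\sigma)\prod_{e=(v,u)}(1+\theta\sigma_v\sigma_u),\qquad\Phi(\sigma)=\prod_e(1+\tau_er_e)^{-1}.$$
The products run over sent edges. Here $\tau_e=\sigma_u$ for the modulated rule and $\tau_e=\theta\sigma_v$ for the weighted rule.

Fix $R$, choose a uniform vertex $o$, and let $I=\{u:d(o,u)<R\}$. We claim that $\Phi(\sigma')/\Phi(\sigma)\to1$ in probability, uniformly over $\sigma'$ that agree with the true spins outside $I$.

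By Lemma 5, we may assume that the $R$-ball is a tree of bounded size with all times above some $\delta>0$. Edges sent before $\delta n$ contribute nothing to the ratio, and for the other edges $r_e=o(1)$ uniformly. For $e$ sent by $v$,
$$r'_e-r_e=W_e^{-1}\sum_{u\in I,\,u<v}(\sigma'_u-\sigma_u)w_u.$$
As a sequence in $e$, this has supremum and total variation $O(1/n)$. Also $\tau'_e=\tau_e$ except at boundedly many edges, each contributing $o(1)$. Thus
$$\log\frac{\Phi(\sigma')}{\Phi(\sigma)}=-\sum_e\tau_e(r'_e-r_e)+o(1).$$
All partial sums of $(\tau_e)$ are $o(n)$, so summation by parts proves the claim.

It follows that $\mathbb E[\sigma_o\mid G_n,o,\sigma_{I^c}]$ converges in distribution to $X_R$, the conditional mean of the root spin given $T$ and the spins at distance $R$. For a second uniform vertex $o'$, we have $\mathbb E\operatorname{ov}^2=\mathbb E[\hat\sigma_o\hat\sigma_{o'}\sigma_o\sigma_{o'}]$, and w.h.p. $o'\notin I$. Hence $\limsup\mathbb E\operatorname{ov}^2\le\mathbb E|X_R|$.

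On any fixed tree, $\mathbb EX_R^2$ is at most the probability that $\theta^2$-percolation connects the root to distance $R$. This is the information–percolation bound [16], and on trees it follows by induction. Crossing an edge multiplies a conditional mean by $\theta$. Two branches with conditional means $X,Y$ combine to give $Z=(X+Y)/(1+XY)$. The pair $(X,Y)$ has density $1+XY$ relative to the product of its symmetric marginals. Taking $\mathbb E_\otimes$ under that product,
$$1-\mathbb EZ^2=\mathbb E_\otimes\frac{(1-X^2)(1-Y^2)}{1-X^2Y^2}\ge(1-\mathbb EX^2)(1-\mathbb EY^2).$$
This completes the induction. Letting $R\to\infty$ gives (2). ∎

## 4. The approximate kernel of the Bethe Hessian

This section does not use the growth model. For a graph with adjacency matrix $A$ and degree matrix $D$, put
$$H=\mathrm{Id}-\theta A+\theta^2(D-\mathrm{Id}),\qquad\tilde H=(\mathrm{Id}+2D)^{-1}H,\qquad\mathcal E(x)=|\tilde Hx|^2/n,$$
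where $|\cdot|$ is the Euclidean norm. Each row of $\tilde H$ has $\ell^1$ norm at most one. On a finite tree rooted at any $o$, with $v^-$ the neighbour of $v$ towards $o$,
$$x^{\mathsf T}Hx=(1-\theta^2)x_o^2+\sum_{v\ne o}(x_v-\theta x_{v^-})^2.\tag{3}$$

**Lemma 7 (small entropy).** Suppose graphs on $[n]$ converge locally in probability to a random locally finite tree. For every $\delta>0$ there is $\eta>0$ such that w.h.p. the set $\{x:|x|^2\le3n,\ \mathcal E(x)\le\eta\}$ is covered by $e^{\delta n}$ Euclidean balls of radius $\delta\sqrt n$.

*Proof.* Fix $\alpha>0$. Choose $K$ so that w.h.p. at most $\alpha n$ vertices have degree above $K$. Let $H'$ be the principal submatrix of $H$ on the other vertices. Its norm is at most $N=1+2K$.

Suppose the $(k+1)$-ball about a retained vertex $o$ is a tree. Let $H_o$ be the restriction of $H'$ to the $k$-ball. By (3), $H_o$ is positive definite and $(H_o^{-1})_{oo}\le(1-\theta^2)^{-1}$. The entries $((\mathrm{Id}-H_o/N)^j)_{oo}$ are nonincreasing in $j$ and sum to $N(H_o^{-1})_{oo}$. Therefore
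$$\big((\mathrm{Id}-H'/N)^{2k}\big)_{oo}=\big((\mathrm{Id}-H_o/N)^{2k}\big)_{oo}\le\frac N{(1-\theta^2)(2k+1)}.$$
The other $o(n)$ diagonal entries are at most $4^k$. For a large constant $k$, the trace is thus at most $\alpha n$ w.h.p.

Every eigenvalue of $H'$ below $N/(4k)$ contributes at least $1/2$ to this trace, so there are at most $2\alpha n$ of them. The remaining eigenvectors, extended by zero, span a space of codimension at most $3\alpha n$. On it, $|\tilde Hx|\ge|H'x|/N\ge|x|/(4k)$.

By the min–max principle, the right singular vectors of $\tilde H$ with singular value below $1/(4k)$ span a space $U$ of dimension at most $3\alpha n$. If $\mathcal E(x)\le\eta=(\delta/8k)^2$, then $x$ is within $\delta\sqrt n/2$ of $U$. The ball of radius $\sqrt{3n}$ in $U$ has a $(\delta\sqrt n/2)$-net of size at most $(1+7/\delta)^{3\alpha n}$. This is at most $e^{\delta n}$ if $\alpha$ was chosen small enough. ∎

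**Lemma 8 (signal).** Consider a broadcast with $\theta\ne0$ on a fixed locally finite tree. Let $h_v^R$ be the $L^2$ projection of $\sigma_v$ onto the span of the spins at distance $R$ from $v$. Then:

1. $h_v^R$ converges in $L^2$ to a limit $h_v$, and $Hh=0$.
2. $\mathbb E(h_v^R)^4\le3$.
3. The number $c(v)=\mathbb E[\sigma_vh_v]=\mathbb Eh_v^2$ is positive whenever $\theta^2$-percolation from $v$ survives with positive probability.

*Proof.* 1. We have $\mathbb E\sigma_u\sigma_v=\theta^{d(u,v)}$. If $u'$ lies beyond a vertex $u$ of the $R$-sphere, then $\sigma_{u'}-\theta^{d(u,u')}\sigma_u$ is orthogonal to all spins in the ball. So $h_v^R$ is also the projection onto the closed span of $\{\sigma_u:d(u,v)\ge R\}$.

These spaces decrease to a space $\mathcal H$ that does not depend on $v$, and $h_v^R$ converges to the projection $h_v$ of $\sigma_v$ onto $\mathcal H$. If $v$ has degree $d$ and $d(u,v)=j\ge1$, then
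$$\mathbb E[(H\sigma)_v\sigma_u]=(1+\theta^2(d-1))\theta^j-\theta\big(\theta^{j-1}+(d-1)\theta^{j+1}\big)=0.\tag{4}$$
Hence $(H\sigma)_v\perp\mathcal H$, which gives $Hh=0$.

2. Flipping the spins at odd distance from $v$ if necessary, assume $\theta>0$. Let $I$ be the interior of the ball and $\partial$ its sphere. By (4), the vector $y$ of projections of the interior spins onto the span of $\sigma_\partial$ satisfies $H_{II}y=\theta A_{I\partial}\sigma_\partial$. The matrix $H_{II}$ is positive definite with nonpositive off-diagonal entries, so its inverse is entrywise nonnegative. Thus $h_v^R$ is a nonnegative combination of spins.

Any four vertices of a tree can be paired by edge-disjoint paths. Their spin correlation equals the product of the two corresponding pair correlations, so it is at most the sum of such products over all three pairings. Hence $\mathbb E(h_v^R)^4\le3(\mathbb E(h_v^R)^2)^2\le3$.

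3. By Lyons' theorem [17], survival with positive probability implies that some probability measure $\lambda$ on rays from $v$ has
$$J=\iint\theta^{-2|\omega\wedge\omega'|}\,d\lambda(\omega)\,d\lambda(\omega')<\infty,$$
where $|\omega\wedge\omega'|$ counts common edges. Following [18], put $Y=\theta^{-R}\sum_{d(u,v)=R}\lambda(\omega\ni u)\,\sigma_u$. Then $\mathbb E[Y\sigma_v]=1$ and $\mathbb EY^2\le J$. So $\mathbb E(h_v^R)^2\ge1/J$ for every $R$. ∎

## 5. The algorithm: proof of Theorem 1(a)

Here $m\ge2$. Fix $\varepsilon>0$ with $(1-\varepsilon)\theta^2>\pi_c$. Write $[x]_L$ for coordinatewise truncation to $[-L,L]$. No step of the algorithm uses arrival times.

### 5.1 Probes

First orient the graph by peeling, as in [19]. In each round, remove all vertices of current degree $m$, and declare their current edges to be their outgoing edges. On $T$, each vertex is removed in the round after its last child, with exactly its true outgoing edges. The first $R$ rounds are a local rule, and the root of $T$ has finitely many descendants. By Lemma 5, w.h.p. all but $o(n)$ vertices of $G_n$ are therefore treated correctly.

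Next *hide* each edge independently with probability $\varepsilon$. Let $G^\circ$ be the graph of visible edges. From now on $H$, $\mathcal E$ and the degrees $D_v$ refer to $G^\circ$.

A *probe* is a vertex with $m$ declared outgoing edges, all hidden. The set $S$ of probes has size $(\varepsilon^m+o(1))n$. For $v\in S$, pick two of these edges at random and call their heads $p_1(v)$ and $p_2(v)$. Write $\langle\cdot\rangle$ for the average over $v\in S$.

Let $\nu$ be the equal mixture of the uniform law on $[n]$ and the empirical laws of $p_1$ and $p_2$. Let $\|\cdot\|_j$ be the $L^j(\nu)$ norm. For finitely supported $F:\mathbb Z_{\ge0}\to\mathbb R$, define
$$Q(x)=\langle F(D_v)x_{p_1}x_{p_2}\rangle-\langle F(D_v)x_{p_1}\rangle^2,\qquad B(x)=\langle\sigma_vF(D_v)x_{p_1}\rangle .$$
The form $Q$ is observable. The quantity $B(x)$ measures how well $x$ predicts the spins of the probes. We will choose $F$ so that $Q\approx B^2$ on the approximate kernel. The role of $F$ is to remove correlations caused by the unknown arrival times.

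For a probe of time $t$ in $T$, put
$$f(t)=\mathbb E[F(D)\mid t],\qquad\kappa(t)=\mathbb E[c(p_1)\mid t],$$
where $c(p_1)$ is given by Lemma 8 in the visible component of $p_1$. Then
$$\kappa(t)=\chi t^{-\chi}\int_0^ty^{\chi-1}\bar c(y)\,dy,$$
where $\bar c(y)\in[0,1]$ is the mean of $c(p_1)$ given that $p_1$ has time $y$. In particular $\kappa$ is continuous.

By Lemma 6, $(1-\varepsilon)\theta^2$-percolation on $T$ has an open ray with positive probability. Every ray contains a step to a parent. So for a set of times $y$ of positive measure, the subtree generated by a parent of time $y$ percolates with positive probability. Lemma 8 gives $\bar c(y)>0$ for these $y$. We may thus fix $t_0\in(0,1)$ with $\kappa(t_0)>0$.

### 5.2 Uniform validation

**Proposition 9.** For every $\gamma\in(0,1)$ there are $F$ and a constant $\Lambda$ such that $|\int_0^1f\kappa-\kappa(t_0)|\le\gamma$ and, w.h.p.,
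$$|Q(x)-B(x)^2|\le\gamma\|x\|_4^2+\Lambda\,\mathcal E(x)\qquad\text{for all }x\in\mathbb R^n.\tag{5}$$

*Proof.* **Step 1: the available functions $f$.** Given its time and fitness, a probe of $T$ has a Poisson visible degree of mean $\Gamma\lambda(t)$, where
$$\lambda(t)=(1-\varepsilon)m\chi t^{\chi-1}\int_t^1y^{-\chi}dy .$$
This decreases strictly from $\infty$ to $0$. We claim that the functions $P_j(t)=\mathbb P(D=j\mid t)$ span a uniformly dense subspace of $C_0((0,1])$.

Suppose a finite signed measure annihilates all of them. If $\beta=0$, summing against $z^j$ shows that the Laplace transform of its image under $\lambda$ vanishes on an interval, so the measure is zero. If $\beta>0$, then $P_j$ is a positive multiple of $(1-y)^{1/\beta}y^j$, where $y=\beta\lambda/(1+\beta\lambda)\in[0,1)$. The measure is then zero by the Weierstrass theorem. Hahn–Banach proves the claim.

**Step 2: choice of $F$.** For $z\in\mathbb R^n$ and $v=\max(3,\lceil tn\rceil)$, put $z^s(t)=\sum_u\mu_v^s(u)z_u$ and
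$$a=\frac{z^++z^-}2,\qquad b=\frac{z^+-z^-}2,\qquad V(t)=\frac12\sum_{s,u}\mu_v^s(u)z_u^2 .$$
Then $a^2+b^2\le V$. With integrals over $(0,1)$, define
$$\bar\Delta_f(z)=\int fa^2-\Big(\int fa\Big)^2+\theta^2\Big[\int fb^2-\Big(\int fb\Big)^2\Big].$$

Let $\varphi$ be a continuous probability density supported on $[t_0,t_1]$, where $t_0<t_1<1$. A probability measure conditioned on a set of mass $p$ has chi-square divergence $1/p-1$ from the original measure. Lemma 4 and Cauchy–Schwarz therefore give
$$0\le\bar\Delta_\varphi(z)\le\frac12\sum_s\sup_{t_0\le t\le t_1}\big(z^s(t)-z^s(t_1)\big)^2\le\big(t_1/t_0-1+o(1)\big)V(t_1).$$
Lemma 4 also gives $V(t)\ge(t_0-o(1))V(t_1)$ for $t\ge t_1$. These errors do not depend on $z$. Taking $t_1$ close to $t_0$, we obtain $\bar\Delta_\varphi(z)\le(\gamma/20)\int V$ and $|\int\varphi\kappa-\kappa(t_0)|\le\gamma/2$.

Replacing $\varphi$ by $f$ changes $\bar\Delta$ by at most $\|f-\varphi\|_\infty(1+\|f+\varphi\|_\infty)\int V$. By Step 1, we can fix $F$ so that $|\int f\kappa-\kappa(t_0)|\le\gamma$ and, w.h.p.,
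$$|\bar\Delta_f(z)|\le\frac\gamma{10}\int V\qquad\text{for all }z.\tag{6}$$

**Step 3: concentration.** Put $\Delta=Q-B^2$. Let $\mathcal F$ be generated by the skeleton, the variables of Lemma 4, the hiding marks, the choices of probe edges and the heads of the visible edges.

We claim that for each $L$ there is $\delta_0>0$ with the following property. For any $\mathcal F$-measurable set $Z\subset[-L,L]^n$ of size at most $e^{\delta_0n}$, w.h.p. every $z\in Z$ satisfies
$$|\Delta(z)-\bar\Delta_f(z)|\le\gamma/4,\qquad\Big|\langle z_{p_1}^2\rangle-\int V\Big|\le1/4.\tag{7}$$

All summands are bounded, so the $o(n)$ peeling errors are negligible and we may use the true orientation. Given $\mathcal F$, the set $S$ and the degrees $D_v$ are fixed, and the hidden heads are independent. If the $i$th chosen edge of $v$ has sign $s_i$, then $z_{p_i(v)}$ has conditional mean $a(v/n)+s_ib(v/n)$.

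By Hoeffding's inequality and a union bound, for small $\delta_0$ the four averages
$$\langle Fz_{p_1}z_{p_2}\rangle,\quad\langle Fz_{p_1}\rangle,\quad\langle\sigma_vFz_{p_1}\rangle,\quad\langle z_{p_1}^2\rangle$$
are within any prescribed constant of their conditional means, simultaneously for all $z\in Z$.

By Lemma 5, the empirical law of $(v/n,D_v,\sigma_v,s_1,s_2)$ over $S$ converges. In the limit the time is uniform, and $(\sigma_v,s_1,s_2)=(\sigma,\sigma\xi_1,\sigma\xi_2)$ is independent of the time and degree. By (1), for $u\le v$ of order $n$, the total variation distance between $\mu_u^s$ and $\mu_v^s$ is $1-(u/v)^\chi+o(1)$.

We may therefore discard a short initial interval of times and split the rest into finitely many short intervals. On each of them, the $\mu_v^s$-means of $z$ and $z^2$ are nearly constant, uniformly over $z\in[-L,L]^n$. It follows that the four conditional means differ by $o(1)$, uniformly in $z$, from
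$$\int f(a^2+\theta^2b^2),\qquad\int fa,\qquad\theta\int fb,\qquad\int V .$$
This proves (7).

**Step 4: all vectors.** By Cauchy–Schwarz, there is a constant $C_F$ with
$$|\Delta(x)-\Delta(z)|\le C_F\|x-z\|_2(\|x\|_2+\|z\|_2).\tag{8}$$
Fix $L\ge\max(20,24C_F/\gamma)$. By Lemma 5, choose $K$ so that w.h.p. the vertices of $G_n$-degree above $K$ have $\nu$-mass at most $1/(8L^4)$. Every other vertex has mass at most $(1+K)/|S|$. Hence for a small constant $\delta\le\delta_0$,
$$|x-y|\le\delta\sqrt n\quad\Longrightarrow\quad\|[x]_L-[y]_L\|_2\le1/L.$$
Apply Lemma 7 to $G^\circ$ with this $\delta$, obtaining $\eta$ and a cover. Let $Z$ consist of the centres of the cover, truncated at $L$. It depends only on $G^\circ$, so (7) applies.

By homogeneity, it suffices to prove (5) when $\|x\|_4=1$. Then $|x|^2\le3n$ and $\|x-[x]_L\|_2\le1/L$.

If $\mathcal E(x)\le\eta$, some $z\in Z$ has $\|x-z\|_2\le2/L$. For this $z$, (7) gives $\int V\le3\|z\|_2^2+1/4\le4$. Combining (6), (7) and (8),
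$$|\Delta(x)|\le\frac\gamma4+\frac\gamma4+\frac{4\gamma}{10}<\gamma .$$
If $\mathcal E(x)>\eta$, then (8) gives $|\Delta(x)|\le C_F\le(C_F/\eta)\mathcal E(x)$. So (5) holds with $\Lambda=C_F/\eta$. ∎

### 5.3 Optimization and rounding

Put $c_0=|\theta|\kappa(t_0)/2$ and $\gamma=c_0^2/20$. Take $F$ and $\Lambda$ from Proposition 9. Let $P$ be the symmetric matrix of the observable quadratic form $Q-\Lambda\mathcal E$. The algorithm finishes as follows.

1. Maximize $\operatorname{tr}(PX)$, to additive error $\gamma$, over $X\succeq0$ with $\sum_u\nu(u)X_{uu}^2\le1$.
2. Draw $n$ independent vectors from $N(0,X)$. Take one, $g$, with $g^{\mathsf T}Pg>2\gamma\|g\|_4^2$, and rescale it so that $\|g\|_4=1$.
3. For a large constant $L'$, output independent signs $\hat\sigma_v$. Their means are $F(D_v)[g_{p_1(v)}]_{L'}/(L'\|F\|_\infty)$ for $v\in S$, and $0$ otherwise.

The feasible set in step 1 is convex and polynomially bounded, and it contains a ball of constant radius about $\mathrm{Id}/2$. The ellipsoid method therefore performs this step in polynomial time.

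**The optimum is large.** For the analysis only, define $x^*_u=[h_u^R]_R$ if the $R$-ball of $u$ in $G^\circ$ is a tree, and $x_u^*=0$ otherwise. Here $h^R_u$ is evaluated at the true spins. This is a bounded local function, so Lemma 5 applies to $\mathcal E(x^*)$, $\|x^*\|_4^4$ and $B(x^*)$.

Let $n\to\infty$ and then $R\to\infty$. On each fixed tree, $[h_u^R]_R\to h_u$ in $L^2$, with norms at most one. Lemma 8, the row bound for $\tilde H$ and dominated convergence give, in probability,
$$\mathcal E(x^*)\to0,\qquad\|x^*\|_4^4\le3+o(1),\qquad B(x^*)\to\theta\int f\kappa .$$
For the last limit we use two facts. Given the tree, $\mathbb E[\sigma_vh_{p_1}]=\theta c(p_1)$. Given the time of the probe $v$, its degree $D_v$ is independent of the subtree generated by $p_1$.

Since $|\theta\int f\kappa|>c_0$, for a large fixed $R$ we have w.h.p.
$$B(x^*)^2\ge20\gamma,\qquad\|x^*\|_4^2\le2,\qquad\Lambda\mathcal E(x^*)\le\gamma .$$
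Thus $x^*x^{*\mathsf T}/2$ is feasible. By (5), its value is at least $(20\gamma-2\gamma-2\gamma)/2=8\gamma$. So step 1 returns $X$ with $\operatorname{tr}(PX)\ge7\gamma$.

**Rounding succeeds.** For $g\sim N(0,X)$, we have $\mathbb E\|g\|_4^4\le3$. Hence $Y=g^{\mathsf T}Pg-2\gamma\|g\|_4^2$ has mean at least $(7-2\sqrt3)\gamma>3\gamma$. Also $Y\le Q(g)\le C\|g\|_4^2$, so $\mathbb EY_+^2\le3C^2$. Cauchy–Schwarz gives $\mathbb P(Y>0)\ge3\gamma^2/C^2$, and step 2 succeeds w.h.p.

By (5), the rescaled vector satisfies $B(g)^2>\gamma$. Moreover,
$$|B(g)-B([g]_{L'})|\le3\|F\|_\infty/L'^3\le\sqrt\gamma/2$$
for large $L'$. Hoeffding's inequality for step 3 now gives, w.h.p.,
$$\operatorname{ov}(\hat\sigma)\ge\frac{\varepsilon^m\sqrt\gamma}{2L'\|F\|_\infty}-o(1).\qquad∎$$

## 6. The paired tree: proof of Theorem 2

Put $\theta=1-2q$. Order each pair at random, and call its nodes $(v,+)$ and $(v,-)$. Their types are $\sigma_v$ and $-\sigma_v$, where the $\sigma_v$ are independent uniform signs. An estimate $\hat\tau$ of the $2n$ types has the same overlap as the estimate $\hat\sigma_v=(\hat\tau_{v,+}-\hat\tau_{v,-})/2$ of $\sigma$. So the two recovery problems are equivalent.

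Contract each pair and discard the initial edge. The result is a uniform attachment graph with $m=2$, independent of $\sigma$. Its local limit is $T$ with $m=2$ and $\beta=0$. An edge $e$ from $(v,i)$ to $(u,j)$ carries the observed sign
$$y_e=ij=\sigma_v\sigma_u\xi_e,$$
where the $\xi_e$ are independent signs of mean $\theta$. The signed graph contains the whole observation. In a ball that is a tree, multiplying each spin by the product of the $y_e$ on its path to the centre produces a broadcast. Call this a gauge change.

**Impossibility.** The posterior is exactly proportional to $\prod_e(1+\theta y_e\sigma_u\sigma_v)$. After the gauge change, Section 3 applies with $\Phi=1$ and gives (2).

**Algorithm.** Use the signed adjacency matrix in $H$. On trees, the gauge change conjugates this matrix to the unsigned one, and the norm bounds are unchanged. So Lemmas 7 and 8 still hold. In $Q$, in $B$ and in the final rounding, replace $x_{p_i}$ by $y_ix_{p_i}$, where $y_i$ is the sign of the chosen edge.

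In Proposition 9, put $s_e=\sigma_v\xi_e$ and include the $\xi_e$ in $\mathcal F$. The hidden heads are then conditionally independent and uniform on $[v-1]$, and $y_iz_{p_i}=s_i\sigma_{p_i}z_{p_i}$. The proof applies with $\chi=1$ and
$$z^s(t)=\frac s{v-1}\sum_{u<v}\sigma_uz_u,\qquad V(t)=\frac1{v-1}\sum_{u<v}z_u^2 .$$
Finally, $\mathbb E[\sigma_vy_1h_{p_1}]=\theta c(p_1)$ given the signed tree, so Section 5.3 applies as well.

The threshold is therefore $\theta^2=1/(4+2\sqrt2)=\sin^2(\pi/8)$. ∎

## 7. Testing: proof of Theorem 3

**(b)** Given the past, two specified edges of $v$ have the same head with probability $(1+\theta^2+o(1))/v$. By the conditional Borel–Cantelli lemma, the number of pairs of parallel edges, divided by $\binom m2\log n$, tends almost surely to $1+\theta^2$.

**(a)** Under the reference law $\mathbb U$, grow a uniform recursive tree and broadcast spins along it from $\sigma_1=1$, $\sigma_2=-1$. Let $r_v$ be the mean of $\sigma_1,\dots,\sigma_{v-1}$, and let $s_v$ be the spin of the parent of $v$. Relative to $\mathbb U$, the CMRT law $\mathbb P$ of the first $n$ vertices and their spins has density
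$$L_n=\prod_{v=3}^n(1+s_vr_v)^{-1}.$$
The labelled tree alone has density $\ell_n=\mathbb E_{\mathbb U}[L_n\mid G_n]$.

Put $b=(1-\theta^2)/3$ and $a=b/4$. Let $E_n$ be the event that $|r_v|\le Kv^{a-1/2}$ for $3\le v\le n$. Then $\mathbb P(E_\infty)\to1$ as $K\to\infty$. Constants below may depend on $K$. Since $|r_v|\le1-2/(v-1)$, the quantities $1-r_v^2$ are uniformly bounded below on $E_n$. We claim that
$$\sup_n\mathbb E_{\mathbb U}\Big[\mathbb E_{\mathbb U}[L_n\mathbf 1_{E_n}\mid G_n]^2\Big]=:C_K<\infty.\tag{9}$$

Take a second, conditionally independent broadcast on the same tree, and mark its quantities with primes. Let $\rho_v$ be the mean of $\sigma_u\sigma'_u$ over $u<v$. Using $(1+sr)^{-1}=(1-sr)/(1-r^2)$, the $v$th factor of $L_nL'_n$ has conditional mean
$$Z_v=1+\frac{r_vr'_v(\rho_v-r_vr'_v)}{(1-r_v^2)(1-r_v'^2)}\ge\frac14 .$$
Define $\tilde{\mathbb U}$ by tilting step $v$ by that factor divided by $Z_v$. The expectation in (9) equals
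$$\tilde{\mathbb E}\Big[\mathbf 1_{E_n\cap E'_n}\prod_{v=3}^nZ_v\Big]\le\tilde{\mathbb E}\exp\Big(C\sum_{v\ge3}v^{2a-1}|\rho_v|\mathbf 1_{E_v\cap E'_v}\Big).\tag{10}$$

On $E_v\cap E'_v$,
$$\tilde{\mathbb E}[\sigma_v\sigma'_v\mid\text{past}]=\frac{\theta^2(\rho_v-r_vr'_v)}{(1-r_v^2)(1-r_v'^2)Z_v}=\theta^2\rho_v+O(v^{2a-1}).$$
So on this event, with martingale differences $|Y_v|\le2$,
$$\rho_{v+1}=\Big(1-\frac{1-\theta^2}v\Big)\rho_v+\frac{Y_v+O(v^{2a-1})}v .$$
Iterating gives $\rho_v=\sum_{j<v}c_{jv}Y_j+O(v^{-b})$ on $E_v\cap E'_v$, with deterministic coefficients $0\le c_{jv}\le Cj^{-1}(j/v)^b$.

By Azuma's inequality, $|\rho_v|\mathbf 1_{E_v\cap E'_v}$ has sub-Gaussian norm $O(v^{-b})$. Since $2a<b$, the triangle inequality shows that the series in (10) has finite sub-Gaussian norm. All its exponential moments are therefore finite, which proves (9).

By (9) and Cauchy–Schwarz, every event $A$ determined by a finite part of the tree history satisfies
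$$\mathbb P(A)\le\mathbb P(E_\infty^c)+\sqrt{C_K\,\mathbb U(A)}.$$
By approximation this extends to all events of the infinite history. Letting $K\to\infty$ gives $\mathbb P\ll\mathbb U$ on tree histories, with density $\lim\ell_n$.

For the converse, write
$$\ell_n=2^{-(n-2)}\sum_{\sigma_3,\dots,\sigma_n}\ \prod_{v=3}^n\frac{1+\theta\sigma_vs_v}{1+s_vr_v}.$$
Changing the parent of one vertex $v$ changes a single factor in each summand, by a ratio bounded above and below in terms of $v$ and $\theta$. Thus $\{\liminf\ell_n>0\}$ is a tail event for the parents, which are independent under $\mathbb U$. It has positive probability, and hence probability one by Kolmogorov's zero–one law. So $\mathbb U\ll\mathbb P$. ∎

## References

1. S. Bhamidi, R. Fan, N. Fraiman, A. Nobel. Community modulated recursive trees and population dependent branching processes. arXiv:2004.02697.
2. J. Jordan. Geometric preferential attachment in non-uniform metric spaces. *Electron. J. Probab.* 18 (2013).
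3. B. Hajek, S. Sankagiri. Community recovery in a preferential attachment graph. arXiv:1801.06818.
4. E. Mossel, J. Neeman, A. Sly. Reconstruction and estimation in the planted partition model. *Probab. Theory Related Fields* 162 (2015); A proof of the block model threshold conjecture. *Combinatorica* 38 (2018).
5. L. Massoulié. Community detection thresholds and the weak Ramanujan property. STOC 2014.
6. J. Wang, M. Xu. Community detection on a randomly growing network. arXiv:2606.07447.
7. A. Ben-Hamou, V. Velona. Inference in balanced community modulated recursive trees. arXiv:2305.15206.
8. B. Bollobás, O. Riordan. Slow emergence of the giant component in the growing $m$-out graph. *Random Structures Algorithms* 27 (2005).
9. R. S. Hazra, R. van der Hofstad, R. Ray. Percolation on preferential attachment models. arXiv:2312.14085.
10. A. Saade, F. Krzakala, L. Zdeborová. Spectral clustering of graphs with the Bethe Hessian. NeurIPS 2014.
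11. L. Dall'Amico, R. Couillet, N. Tremblay. Revisiting the Bethe-Hessian: improved community detection in sparse heterogeneous graphs. NeurIPS 2019.
12. S. Mohanty, P. Raghavendra, D. X. Wu. Robust recovery for stochastic block models, simplified and generalized. arXiv:2402.13921.
13. D. Dong, T. McKenzie. Bethe Hessian recovery through the Kesten–Stigum regime. arXiv:2610.41802.
14. S. Hopkins, D. Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. FOCS 2017.
15. N. Berger, C. Borgs, J. Chayes, A. Saberi. Asymptotic behavior and distributional limits of preferential attachment graphs. *Ann. Probab.* 42 (2014).
16. Y. Polyanskiy, Y. Wu. Application of the information-percolation method to reconstruction problems on graphs. *Math. Stat. Learn.* 2; E. Abbe, E. Boix-Adserà. An information-percolation bound for spin synchronization on general graphs. *Ann. Appl. Probab.* 30 (2020).
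17. R. Lyons. Random walks, capacity and percolation on trees. *Ann. Probab.* 20 (1992).
18. W. Evans, C. Kenyon, Y. Peres, L. Schulman. Broadcasting on trees and the Ising model. *Ann. Appl. Probab.* 10 (2000).
19. J. Sreedharan, A. Magner, A. Grama, W. Szpankowski. Inferring temporal information from a snapshot of a dynamic network. *Sci. Rep.* 9 (2019).
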